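\documentclass[12pt,leqno]{amsart}
\usepackage{a4,amsmath,amssymb,amsthm}
\newtheorem{thmI}{Theorem}
\renewcommand{\thethmI}{\Roman{thmI}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\ff}{\mathbb F}
\newcommand{\pp}{\mathbb P}
\newcommand{\mc}{\mathcal}
\newcommand{\Lar}{\mathcal L_{\rm ring}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\dv}{div}

\title[Hilbert's 10th Problem for function fields]{Hilbert's 10th Problem for function fields over non-closed fields of characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that Hilbert's 10th Problem is unsolvable for every function field in one variable over a field of characteristic zero which is neither algebraically closed nor real closed. For a rational function field $K(T)$, it suffices to take coefficients in $K_0(T)$, where $K_0$ is any finitely generated subfield whose algebraic closure is not contained in $K$. This answers a question of Daans.
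\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a field and $F_0$ a finitely generated subfield. Hilbert's 10th Problem for $F$ with coefficients in $F_0$ asks for an algorithm deciding whether a system of polynomial equations over $F_0$ has a solution in $F$. If there is none, we say that the \emph{existential $\Lar(F_0)$-theory of $F$ is undecidable}. Our subject is the case where $F/K$ is a \emph{function field in one variable}, that is, a finitely generated extension of transcendence degree $1$.

\begin{thmI}\label{TI:main}
Let $K$ be a field of characteristic $0$ which is neither algebraically closed nor real closed. Every function field in one variable $F/K$ has a finitely generated subfield $F_0$ such that the existential $\Lar(F_0)$-theory of $F$ is undecidable.
\end{thmI}

The first result of this kind is due to Denef \cite{Den78}, for $K(T)$ with $K$ real. Kim and Roush treated $\mathbb C(T_1,T_2)$ and rational function fields over subfields of non-dyadic $p$-adic fields \cite{KR92,KR95}. These results were extended to non-rational function fields by Moret-Bailly \cite{Mor05} and Eisentr\"ager \cite{Eis04,Eis07}, and Demeyer \cite{Dem} treated a class of valued base fields. Closest to Theorem~\ref{TI:main} are the results of Becher, Daans and Dittmann \cite{BDD} and of Daans \cite{Daa}, which give its conclusion when $K$ is large or contains a suitable large subfield. All of these works place a condition on $K$ in terms of orderings, valuations or large subfields. Theorem~\ref{TI:main} shows that no such condition is needed.

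For rational function fields we can also prescribe the coefficients.

\begin{thmI}\label{TI:rational}
Let $K$ be a field of characteristic $0$ and $K_0$ a finitely generated subfield whose algebraic closure is not contained in $K$. Then the existential $\Lar(K_0(T))$-theory of $K(T)$ is undecidable.
\end{thmI}

This answers the Question in the introduction of \cite{Daa}, whose positive characteristic case is covered by \cite[Corollary 1.6]{Feh}. For example, Theorem~\ref{TI:rational} applies with $K_0=\qq$ to every proper subfield of $\overline\qq$, such as $\qq^{\rm ab}$ or $\qq^{\rm solv}$.

A function field in several variables is a function field in one variable over a field to which Theorem~\ref{TI:main} applies. Real function fields are covered by \cite[Theorem 1.1]{Mor05}. In characteristic $0$, this leaves only the function fields of curves over algebraically closed fields and the non-real function fields of curves over real closed fields. We do not settle these cases; in particular, the problem for $\mathbb C(T)$ remains open.

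We use Denef's model of the integers on an elliptic curve. However, we do not obtain multiplication from a definition of a valuation ring. Instead, we fix an odd prime $p$ and a non-trivial $p$-Sylow subgroup of the absolute Galois group of the base field, and distinguish three cases according to the arithmetic of its fixed field $M$.

In the first case, the Galois action on the $p$-power torsion of some elliptic curve is sufficiently non-commutative. A single norm equation then defines multiplication by powers of $p$, and we show that this is enough for undecidability. If there is no such elliptic curve, then a modular curve provides a cover of $\pp^1$ to which all non-$p$-th powers of $M$ lift, and which has prescribed local behaviour above $1$. This turns negative information about $M$ into existential information. The second and third case depend on whether certain Fermat-type curves have enough $M$-points. If they do, we obtain witnesses over extensions of unbounded degree, and bound the degree by Riemann--Roch for an order in a cyclic algebra. If they do not, the lack of points allows us to read off the exact value of a function from finitely many $p$-th power classes.

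\section{Preliminaries on fields and valuations}

All fields have characteristic $0$, and $p$ denotes an odd prime. We write $G_L$ for the absolute Galois group of a field $L$, and $Lw$ for the residue field of a valuation $w$. All valuations are $\zz$-valuations which are trivial on the base field under consideration.

If $L$ contains a primitive $p$-th root of unity $\zeta_p$, we write $(a,b)$ for the cyclic algebra of degree $p$ given by $a,b\in L^\times$. Its \emph{residue} $\partial_w(a,b)$ is the class of $a^{w(b)}b^{-w(a)}$ in $Lw^\times/Lw^{\times p}$. It is trivial if $(a,b)$ splits over the completion at $w$. A Brauer class over $L(X)$ all of whose residues are trivial comes from $L$. See \cite[Chapters 6 and 7]{GS} for these facts.

A \emph{$p$-closure} of a field $k$ is the fixed field $M$ of a $p$-Sylow subgroup of $G_k$. Finite subextensions of $M/k$ have degree prime to $p$, so $k^\times\cap M^{\times p}=k^{\times p}$. The field $M$ contains $\zeta_p$ and is quadratically closed. We will often use that, in a finite extension of degree prime to $p$, every valuation has an extension whose ramification index and residue degree are prime to $p$.

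\begin{lem}\label{L:RH}
Let $t$ be a non-constant function on a curve of genus $\mathfrak g$. There are at most $3\mathfrak g+3$ values all of whose preimages under $t$ have multiplicity divisible by $p$.
\end{lem}
\begin{proof}
If there are $r$ such values, then $(r(1-1/p)-2)\deg t\le 2\mathfrak g-2$ by the Riemann--Hurwitz formula.
\end{proof}

For a subset $Y$ of a field $L$, we say that $c\in L$ is \emph{$Y$-flat in $L$} if
$$1+cy\in L^{\times p}\quad\text{for all }y\in Y.$$
We call a subfield $k\subseteq K$ \emph{full} if it is relatively algebraically closed and the following holds for all odd primes $p$, all finite extensions $k'/k$ and all finite $Y\subseteq k'^\times$ with $|Y|\geq4$: if $Kk'$ has a non-zero $Y$-flat element, then so does $k'$. In this case each such $k'$ is full in $Kk'$. This notion only serves to control the coefficients. For Theorem~\ref{TI:main} one may take $k=K$ throughout.

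The next statement is the construction of Denef and Moret-Bailly.

\begin{prop}\label{P:model}
Let $k$ be relatively algebraically closed in $K$. Let $C/k$ be a smooth projective geometrically integral curve with a rational point, and $E/k$ an elliptic curve. There is a geometrically integral double cover $\tilde C\to C$ and a morphism $z:\tilde C\to E$ of degree prime to $p$, both defined over $k$, with the following property. If $F=K(\tilde C)$ is identified with $K(C)^2$ by a basis of $k(\tilde C)/k(C)$, then the subgroup $\End_k(E)z$ of $E(F)$ is existentially definable in $K(C)$ with parameters in $k(C)$.
\end{prop}
\begin{proof}
Let $\pi:E\to\pp^1$ be the quotient by $\pm1$, normalised to be ramified over $0$ and \'etale over $\infty$. Take a general pencil in the linear system of a large multiple, prime to $p$, of the rational point. This gives $f:C\to\pp^1$ of degree prime to $p$, with no ramification index above $2$, and \'etale over $\infty$ and the branch points of $\pi$.

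By \cite[Theorem 1.8(ii)]{Mor05} we may multiply $f$ by an integer, preserving these properties, so that the following holds for $\tilde C=C\times_{\pp^1}E$ and its involution $\iota$ over $C$. Over any extension of $k$, each morphism $h:\tilde C\to E$ with $h\circ\iota=-h$ factors through the projection $z$. Thus the existentially definable group $\{h\in E(F)\mid h\circ\iota=-h\}$ equals $\End_k(E)z\oplus E[2](k)$. Its double has finite index in $\End_k(E)z$, which is therefore existentially definable.
\end{proof}

\section{Elliptic curves over $p$-closed fields}

Let $M$ be a $p$-closure of a field $k$, and assume given $\alpha\in k^\times\setminus M^{\times p}$. We call $M$ \emph{wide} if there are a finite extension $M'/M$, an elliptic curve $E/M'$ and a commutator $\gamma$ of two elements of $G_{M'}$ which acts on the Tate module $T_pE$ as $1+pU$ with $U$ invertible.

By a \emph{cover} we mean a finite morphism $s:Z\to\pp^1$ from a smooth projective curve, not necessarily connected. We also write $s$ for the coordinate of $\pp^1$. A function is a \emph{$p$-th power above $0$} if it is a $p$-th power in the completed local field of $Z$ at every closed point over $s=0$. An element of $M$ \emph{lifts} if it lies in $s(Z(M))$.

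\begin{prop}\label{P:modular}
Suppose that $M$ is not wide. There are a cover $Z$ over $M$ and $\beta\in M^\times$ such that $\beta s$ is a $p$-th power above $0$, and all but finitely many $c\in M$ with $1+c\notin M^{\times p}$ lift.
\end{prop}
\begin{proof}
Let $\mc E$ be an elliptic curve over $M(j)$ with invariant $j$ and split multiplicative reduction at $j=\infty$. Over the completion $M(\!(q)\!)$ at this place it is the Tate curve \cite[Chapter V]{Sil}. Let $P$ be a point of order $p$, and let $X$ be the smooth projective curve with function field $L=M(j)(P)$.

Choose a basis of $T_p\mc E$ whose first vector reduces to $P$. Then $G_L$ acts through matrices
$$\begin{pmatrix}1+p{*}&\chi_1\\ p\chi_2&1+p{*}\end{pmatrix}.$$
Modulo $p$, the entries $\chi_1,\chi_2$ are characters $G_L\to\ff_p$, and a different choice of basis multiplies each by a non-zero constant. Let $u_1,u_2\in L^\times$ correspond to them by Kummer theory.

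The points of order $p$ are conjugate over $M(j)$, since the geometric monodromy group is ${\rm SL}_2(\ff_p)$. Hence $X$ has rational points $Q_1,Q_2$ over $j=\infty$ at which $P$ is represented on the Tate curve by $\zeta_p$ and by $q^{1/p}$, respectively. The completions are $M(\!(q)\!)$ and $M(\!(q^{1/p})\!)$. Using the basis of $T_p\mc E$ given by roots of unity and roots of $q$, in the appropriate order, we find:
\begin{itemize}
\item at $Q_1$, the function $u_2$ is a $p$-th power, and $u_1$ is $q^e$ times a $p$-th power, with $p\nmid e$;
\item at $Q_2$, the order $m$ of $u_2$ is prime to $p$.
\end{itemize}

Let $S\ni Q_1,Q_2$ be a finite set of closed points outside which $\mc E$ has good reduction and $u_1,u_2$ are units. We claim that, for every closed point $x\notin S$,
\begin{equation}\label{E:dep}
u_1(x)\text{ and }u_2(x)\text{ are linearly dependent in }M(x)^\times/M(x)^{\times p}.
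\end{equation}
Otherwise there are elements of $G_{M(x)}$ on which $(\chi_1,\chi_2)$ takes the values $(1,0)$ and $(0,1)$. They act on $T_p\mc E_x$ as $1+A_1$ and $1+A_2$, where $A_1,A_2$ lie in $J=\left(\begin{smallmatrix}p\zz_p&\zz_p\\p\zz_p&p\zz_p\end{smallmatrix}\right)$. Modulo $J^3=pJ$, their commutator is $1+A_1A_2-A_2A_1\equiv1+p\,{\rm diag}(1,-1)$. Then $M$ would be wide. This proves \eqref{E:dep}.

Let $d$ be a large power of $2$. By Riemann--Roch there is a function on $X$ with polar divisor $dQ_1$ which takes the value $-1$ at $Q_2$ and vanishes on $S\setminus\{Q_1,Q_2\}$. Let $s$ be its inverse. The norm $N_{L/M(s)}(u_2)$ is a unit away from $0,-1,\infty$, has order $m$ at $-1$, and is a $p$-th power in $M(\!(s)\!)$. Hence it equals $(1+s)^m$ times the $p$-th power of a monomial.

For $0\le i<p$ let $X_i\to X$ be given by a $p$-th root of $u_1u_2^i$. Let $U\subseteq\pp^1\setminus\{0,-1,\infty\}$ be the open set over which $X$ is \'etale. Consider the finite \'etale cover of $U$ whose geometric fibre over $c$ consists of the pairs $(i,\Delta)$, where $\Delta$ is a non-empty subset of the geometric fibre of $X_i$ over $c$ which maps injectively to $X$. Let $Z$ be its smooth completion.

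Let $c\in U(M)$ with $1+c\notin M^{\times p}$. By the computation of the norm, some closed point $x$ over $c$ has $u_2(x)\notin M(x)^{\times p}$. By \eqref{E:dep}, $x$ lifts to an $M(x)$-point of some $X_i$. The Galois orbit of this point gives an $M$-point of $Z$ over $c$.

Finally choose $\beta$ such that $\beta s=q^d(1+O(q))$ at $Q_1$. Then $\beta s=t^d$ with $t=q(1+O(q))$, and each $u_1u_2^i$ is $t^e$ times a $p$-th power at $Q_1$. Let $\hat L$ be a completed local field of $Z$ over $0$, with corresponding Galois-stable set $\Delta$. As $M$ contains the $d$-th roots of unity, $\hat L(t)/\hat L$ has degree dividing $d$, and all $d$ points of the fibre of $X$ are rational over $\hat L(t)$. So are therefore the elements of $\Delta$. Hence $t$, and with it $\beta s$, is a $p$-th power in $\hat L(t)$. Since $p\nmid d$, it follows that $\beta s$ is a $p$-th power in $\hat L$.
\end{proof}

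\begin{cor}\label{C:covers}
Suppose that $M$ is not wide. For every sufficiently large finite subextension $k'$ of $M/k$, every finite $Y\subseteq k'^\times$ and each $\delta\in\{s,\alpha\}$, there is a cover $Z(Y,\delta)$ over $k'$ such that $\delta$ is a $p$-th power above $0$, and every element of $M$ which is not $Y$-flat in $M$ lifts.
\end{cor}
\begin{proof}
Take $k'$ such that $Z$ and $\beta$ from Proposition~\ref{P:modular} are defined over $k'$, and $\beta s$ is a $p$-th power above $0$ already over $k'$. By taking disjoint unions we may assume $Y=\{y\}$. For $\varepsilon\in k'^\times$ put
$$r(s)=(1+ys)(1+\nu s)^p-1,\qquad\text{where } y+p\nu=\varepsilon/\beta.$$
Then $\beta r/(\varepsilon s)$ is a $p$-th power in $k'(\!(s)\!)$. So on the normalised pullback $Z_\varepsilon$ of $Z$ along $r$, the function $\varepsilon s$ is a $p$-th power above $0$, and almost all $c\in M$ with $1+yc\notin M^{\times p}$ lift.

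Take $Z_1$ if $\delta=s$, and the normalisation of $Z_1\times_{\pp^1}Z_\alpha$ if $\delta=\alpha$. Finitely many elements $c$, all non-zero, remain to be lifted. Add a component given by a $p$-th root of $\delta h$, where $h\in k'(s)$ satisfies $h(0)=1$ and has a simple zero at each of them.
\end{proof}

The second case distinction concerns the following condition.
\begin{equation}\tag{$*$}\label{E:star}
\text{For each finite }Y\subseteq M,\text{ some }c\in M\text{ is $Y$-flat but not $k$-flat in }M.
\end{equation}

\begin{lem}\label{L:rigid}
If \eqref{E:star} fails, there are a finite subextension $k'$ of $M/k$ and a finite set $Y_0\subseteq k'^\times$ such that:
\begin{enumerate}
\item $0$ is the only $Y_0$-flat element of $k'$;
\item for each $\theta\in M$ there is at most one $v\in k'$ such that $\theta-v$ is $Y_0$-flat in $M$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Y\ni0$ be finite and such that $Y$-flat elements of $M$ are $k$-flat. Let $b_1,\dots,b_r$ be a $k$-basis of $k'=k(Y)$, and put $Y_0=(b_1Y+\dots+b_rY)\setminus\{0\}$. The identity
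$$1+c(x+by)=(1+cx)\Bigl(1+\frac{cb}{1+cx}\,y\Bigr)$$
shows that an $(x+bY)$-flat element is $(x+bk)$-flat. Applying this to one summand at a time, we see that $Y_0$-flat elements of $M$ are $k'$-flat.

No $c\in k'^\times$ is $\{-1/c\}$-flat, which gives (1). If $\theta-v$ is $k'$-flat, then $(\theta-x)/(v-x)\in M^{\times p}$ for all $x\in k'\setminus\{v\}$. If this also holds for some $v'\ne v$, then $(v-x)/(v'-x)\in M^{\times p}$ for all $x\in k'\setminus\{v,v'\}$. But this quotient takes the value $\alpha$. This gives (2).
\end{proof}

\section{Central simple algebras over function fields}

We need to bound the degree of a point at which a family of cyclic algebras splits. Effectivity statements of this type go back to Colliot-Th\'el\`ene and Coray \cite{CTC} for conic bundles, and the use of orders to Salberger \cite{Sal}. We prove the uniform version that we require.

\begin{prop}\label{P:bound}
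Let $s:B\to\pp^1$ be a cover over a field $F\ni\zeta_p$. There is an integer $N$ with the following property. Let $a,b,f\in F^\times$ with $a\neq b$, and put
$$g=\frac{1+as}{1+bs},\qquad B^\circ=B\setminus s^{-1}\{\infty,-1/a,-1/b\}.$$
If $(g,f)$ splits at a closed point of $B^\circ$ of degree prime to $p$, then it splits at such a point of degree at most $N$.
\end{prop}
\begin{proof}
We may assume that $B$ is connected and has a closed point of degree prime to $p$. By Riemann--Roch it then has infinitely many. Fix four of them with distinct images in $\pp^1$. If $A=(g,f)$ is split over $F(B)$, one of these will do. So assume that $A$ is a division algebra, and let $P$ be the given point.

Let $H$ be the fibre of $s$ over $-1/b$, and write $(m)$ for the twist by $\mc O(mH)$. Let $\Sigma$ be the sum of the three removed fibres, so that $\Sigma\sim3H$. Let $\xi,\eta$ be standard generators of $A$, with $\xi^p=g$ and $\eta^p=f$. Then
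$$\mc A=\bigoplus_{0\le i,j<p}\mc O(-i)\,\xi^i\eta^j$$
is an order in $A$, and it is Azumaya on $B^\circ$. As a vector bundle it does not depend on $a,b,f$. Fix $m_1$ with $H^1(\mc A(m_1-3))=0$.

The fibre of $\mc A$ at $P$ is a matrix algebra, so there is a left ideal $\mc I\subseteq\mc A$ with quotient $F(P)^p$. Let $m_0$ be the least integer such that
$$\chi(\mc I(m_0))=\chi(\mc A)-p\deg P+p^2m_0\deg H>0.$$
Since $A$ is a division algebra, a non-zero section gives an injection $\mc A\to\mc I(m_0)$ with torsion cokernel. Hence $H^1(\mc I(m-3))=0$ for $m=m_0+m_1$. We can therefore find a section $\sigma$ of $\mc I(m)$ which restricts along $\Sigma$ to a generator of $\mc O(m)\cdot 1$.

The section $\Nrd(\sigma)$ of $\mc O(pm)$ vanishes at $P$ and nowhere on $\Sigma$. Write its divisor as $P+P'$. Then $\deg P'=pm\deg H-\deg P$ is prime to $p$, and by minimality of $m_0$ it is at most $p(m_1+1)\deg H-\chi(\mc A)/p$. Choose a point $Q$ of $P'$ whose degree and multiplicity are prime to $p$. If $Q=P$, we are done. Otherwise $\Nrd(\sigma)$ has order prime to $p$ at $Q$. If the fibre of $\mc A$ at $Q$ were a division algebra, $\sigma$ would locally be a unit times a power of a uniformiser, and this order would be divisible by $p$. So $A$ splits at $Q$.
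\end{proof}

\section{Existential definability in function fields}\label{S:def}

In this section $k$ is a full subfield of $K$, and $C$, $E$, $F$, $z$ are as in Proposition~\ref{P:model}. \emph{Definable} means existentially definable in $K(C)$ with parameters in $k(C)$. A \emph{place at} a closed point of $E_K$ is a valuation of $F$ above that point whose ramification index and residue degree are prime to $p$. Such places exist because $p\nmid\deg z$.

For fixed $N$, it is a definable condition that a member of a family of varieties has a point over an extension of $F$ of degree prime to $p$ and at most $N$. Indeed, it is equivalent to the existence of a point over $F[X]/(G)$ for some monic $G$ of such a degree.

The first result will be applied when the $p$-closure is wide.

\begin{prop}\label{P:wide}
Suppose that $\End_k(E)=\zz$ and $E[2]\subseteq E(k)$. Suppose that some $\gamma\in G_k$ fixes all torsion points of order prime to $p$ and acts on $T_pE$ as $1+pU$ with $U$ invertible. Then $\{(p^jz,mz,p^jmz)\mid j\ge0,\ m\in\zz\}$ is definable.
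\end{prop}
\begin{proof}
Let $\Omega$ be the \'etale $k$-algebra of the set of points of exact order $p^2$. Let $\mc R\subseteq F^\times$ be the definable group generated by the $p$-th powers and the norms from $\Omega\otimes_kF$. Let $e$ be a point of order $2$, and let $t\in k(E)$ have divisor $2(e)-2(0)$. The function $t$ is even. We claim that, for odd $m,m'\in\zz$,
\begin{equation}\label{E:norm}
t(pm'z)/t(pmz)\in\mc R\iff m'/m\in\pm p^\zz.
\end{equation}

Let $q\ge p$ be a power of $p$. Comparing divisors gives $\kappa,c_q\in k^\times$ with
$$t(z)t(z+e)=\kappa,\qquad\prod_{\tau\in E[q]}t(z-\tau)=c_q\,t(qz).$$
Multiplying the second identity by its translate under $e$ yields $c_q^2=\kappa^{q^2-1}$. So $c_q/c_p$ is a $p$-th power. Sending a point $\tau$ of order $p^j\geq p^2$ to $p^{j-2}\tau$ is Galois equivariant, so the product of the $t(z-\tau)$ over $E[q]\setminus E[p]$ is a norm from $\Omega\otimes k(E)$. Substituting $mz$ or $m'z$ for $z$ proves the implication from right to left.

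If $m'/m\notin\pm p^\zz$, there is a point $\tau$ of order prime to $2p$ which is killed by exactly one of $m,m'$. The quotient in \eqref{E:norm} has order $\pm2$ at $\tau$. A lift of $\gamma$ to $G_K$ fixes $\tau$, and its orbits on the points of order $p^2$ all have size $p$. So, for a place $w$ at $\tau$, all field factors of $\Omega\otimes Fw$ have degree divisible by $p$. Thus $w(\mc R)\subseteq p\zz$, and \eqref{E:norm} follows.

Write $m\sim m'$ for the relation \eqref{E:norm}. The powers of $p$ are the odd $q$ with $q\sim1$ which are congruent to $1$ or $p$ modulo $p^2-1$. It remains to show, for such $q$, that
$$n=qm\iff 2n+jq\sim2m+j\quad\text{for }j=1,3,\dots,27.$$
Suppose that the right side holds and $\varepsilon=2(n-qm)\ne0$. Five consecutive numbers $2m+j$ have the same sign and absolute value at least $5$. The corresponding ratios $q+\varepsilon/(2m+j)\in\pm p^\zz$ are strictly monotone, so three consecutive ones have the same sign. As they lie in $\pm p^\zz$, the larger gap between them is more than twice the smaller. But the quotient of the gaps is $(x+4)/x$ for some $x\ge5$, a contradiction.
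\end{proof}

For the rest of this section, let $M$ be a $p$-closure of $k$ and $\alpha\in k^\times\setminus M^{\times p}$. Assume that $k$ contains $\zeta_p$ and $i=\sqrt{-1}$, and that the conclusion of Corollary~\ref{C:covers} holds with $k'=k$. Note that $\alpha$ is not a $p$-th power in any extension of $K$ of degree prime to $p$.

We first isolate the constants by a genus argument, in the manner of \cite{Koe02}.

\begin{lem}\label{L:constants}
There is a definable set $D\subseteq F$ with $k\subseteq D\subseteq K$.
\end{lem}
\begin{proof}
Let $\mathfrak g$ be the genus of $F$, and put $h=X^{3\mathfrak g+4}-2$ and $Z=Z(\{1\},s)$. Let $D$ consist of those $t\in F$ for which $1+h(t)\in F^{\times p}$, or $h(t)$ is the image of a point of $Z$ over an extension of $F$ of degree prime to $p$ and at most $\deg(Z/\pp^1)$. By Corollary~\ref{C:covers}, $k\subseteq D$. For non-constant $t\in D$, all zeros of $1+h(t)$ or all zeros of $h(t)$ would have multiplicity divisible by $p$. This contradicts Lemma~\ref{L:RH}.
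\end{proof}

From now on $E$ is the curve $y^2=x^3-2x$. It has endomorphism ring $\zz[i]$, and the point $(-1,1)$ has infinite order. Let $E(D)$ consist of the origin and the points with coordinates in $D$. Let $\mc N$ be the set of primes $\ell$ with $\ell\equiv1\bmod4$ and $\ell\equiv2\bmod p$. Define $L_\ell\in\qq(X)$, of degree $\ell^2$, by $x(\ell z)=L_\ell(x(z))$.

For $\ell\in\mc N$, the groups $(\zz[i]/\ell)^\times$ and $E[\ell]$ have order prime to $p$. So the pro-$p$ group $G_M$ fixes $E[\ell]$, and then also all $\ell$-division points of points of $E(M)$. As $M$ is quadratically closed, we obtain
\begin{equation}\label{E:fibres}
L_\ell^{-1}(\pp^1(M))\subseteq\pp^1(M).
\end{equation}

An \emph{evaluation relation} is a definable set $R\subseteq\zz[i]z\times E(D)\times E(D)$ such that
\begin{enumerate}
\item[(a)] if $(nz,a,b)\in R$, then $2(b-na)=0$;
\item[(b)] $(\ell z,a,\ell a)\in R$ for all $\ell\in\mc N$ and $a\in E(k)$.
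\end{enumerate}

\begin{prop}\label{P:star}
If \eqref{E:star} holds, there is an evaluation relation.
\end{prop}
\begin{proof}
Let $B=Z(\{1\},\alpha)$, and let $N$ be given by Proposition~\ref{P:bound} for $B_F$. For $n\neq0$, $a,b\in E(D)$ and $\kappa,\lambda\in D\setminus\{0\}$ put
$$t=x(z-a),\qquad f=\kappa\,\frac{x(nz-b)}{t},\qquad g=\frac{\lambda+\alpha ts}{\lambda+ts}.$$
Let $R$ consist of the triples $(nz,a,b)$ such that, for some $\kappa,\lambda$, the algebra $(g,f)$ splits at a closed point of $B_F^\circ$ of degree prime to $p$ and at most $N$. Splitting is expressed by a norm equation, so $R$ is definable.

(a) Let $Q$ be such a point. Extend a place at $a$ to a valuation $w$ of $F(Q)$ with ramification index and residue degree prime to $p$. Then $\alpha$ is not a $p$-th power in $F(Q)w$, so $Q$ cannot reduce to a point of $B$ over $0$. Thus $w(s(Q))\le0$. As $w(t)<0$, the element $g(Q)$ is a unit with residue $\alpha$. The triviality of $\partial_w(g(Q),f)$ now gives $p\mid w(f)$. If $b\neq na$, the order of $f$ at $a$ is $2$ or $4$. Hence $b=na$.

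(b) Take $\kappa=\ell^2$. Then $f=\ell^2L_\ell(t)/t$ has the value $1$ at $t=\infty$. By \eqref{E:fibres} we can write $f=\prod_j(t-y_j)^{m_j}$ with $y_j\in M$ and $\sum m_j=0$. By \eqref{E:star} there are $c\in M^\times$ and $\lambda\in k^\times$ with
$$1+cy_j,\ 1+\alpha cy_j\in M^{\times p}\ \text{ for all }j,\qquad1+\lambda c\notin M^{\times p}.$$
So $\lambda c$ lifts to some $Q\in B(M)$, and $g(Q)=(1+\alpha ct)/(1+ct)$.

Consider $(g(Q),f)$ over $M(t)$. Its residues at the $y_j$ are trivial. So is its residue at $-1/c$, because $f(-1/c)=\prod(1+cy_j)^{m_j}$, and likewise its residue at $-1/(\alpha c)$. The class is therefore constant, and evaluation at $\infty$ shows that it equals $(\alpha,1)$. So the algebra splits over $k'(t)$ for some finite subextension $k'$ of $M/k$ with $Q\in B(k')$. Since $[Fk':F]$ is prime to $p$, the algebra $(g,f)$ splits at the closed point of $B_F^\circ$ under $Q$, which has degree prime to $p$. Now apply Proposition~\ref{P:bound}.
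\end{proof}

\begin{prop}\label{P:notstar}
If the conclusion of Lemma~\ref{L:rigid} holds with $k'=k$, there is an evaluation relation.
\end{prop}
\begin{proof}
Enlarge $Y_0$ so that it contains $1$ and $\alpha$ and has at least four elements. Since $k$ is full, $0$ is the only $Y_0$-flat element of $K$. Choose $\rho\in k^\times$ such that $\rho Y_0$ is disjoint from $Y_0$, and put $Y=Y_0\cup\rho Y_0$.

Let $Z=Z(Y_0,s)$ and $Z^\circ=s^{-1}(\mathbb A^1)$. By Riemann--Roch there is $N$ such that each divisor on $Z^\circ$ is linearly equivalent on $Z^\circ$ to an effective divisor of degree at most $N$. For non-constant $\sigma\in F$, let $A_\sigma$ be the \'etale $F$-algebra $k(Z)\otimes_{k(s)}F$, where $s\mapsto\sigma$. For $u\in F^\times$, let $S(\sigma,u)$ be the definable condition that
$$u=N_{A_\sigma/F}(\xi)\,r^p\,\sigma^j(1+h_1\sigma+\dots+h_N\sigma^N)$$
for some $\xi\in A_\sigma^\times$, $r\in F^\times$, $0\le j<p$ and $h_1,\dots,h_N\in D$. It has the following properties.
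\begin{enumerate}
\item[(i)] If $S(\sigma,u)$ holds and $w(\sigma)>0$, then $\partial_w(\sigma,u)$ is trivial.
\item[(ii)] Let $u\in k(s)$ with $u(0)=1$. If all finite zeros and poles of $u$ lie in $M$ and none is $Y_0$-flat in $M$, then $S(\sigma,u(\sigma))$ holds.
\end{enumerate}
For (i), note that $\sigma$ becomes a $p$-th power in $A_\sigma$ after completing at $w$. By the projection formula, $(\sigma,N_{A_\sigma/F}(\xi))$ splits over the completion. The other factors clearly have trivial residue.

For (ii), every finite zero or pole of $u$ lies under a closed point of $Z^\circ$ of relative degree prime to $p$. So there is a divisor $\mathfrak d$ on $Z^\circ$ with $s_*\mathfrak d\equiv\dv(u)\bmod p$ on $\mathbb A^1$. Write $\mathfrak d$ as the sum of a principal divisor $\dv(\xi)$ and an effective divisor of degree at most $N$. Then $u=N_{k(Z)/k(s)}(\xi)r^ph$ with $r\in k(s)^\times$ and $h\in k[s]$ of degree at most $N$. Since $u(0)=1$, the argument for (i) shows that $(s,h)$ has trivial residue at $0$. So the lowest coefficient of $h$ is a $p$-th power and can be absorbed into $r^p$. This proves (ii).

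For non-constant $\sigma,g\in F$ and $c\in D$, let $V(\sigma,g,c)$ be the condition
$$\exists\mu\in D\setminus\{0\}:\ \bigwedge_{y\in Y}S(\sigma,u_y),\qquad\text{where }u_y=1+y(g-c)/\mu.$$

\smallskip\noindent\textbf{Claim 1:} \emph{Let $\sigma,g\in K(E)$, and let $\sigma$ have a zero of order $1$ or $2$ at $e\in E(K)$. If $V(\sigma,g,c)$ holds, then $g(e)=c$.}

Apply (i) to a place at $e$. It shows that any quotient of products of the $u_y$ which is a unit at $e$ has its value in $K^{\times p}$. If $g$ had a pole at $e$, then $u_\alpha/u_1$ would have the value $\alpha$. So $c'=(g(e)-c)/\mu$ lies in $K$. At most one of the values $1+yc'$ is zero. Hence $c'$ or $\rho c'$ is $Y_0$-flat in $K$, and $c'=0$.

\smallskip\noindent\textbf{Claim 2:} \emph{For each $\ell\in\mc N$ there is $e\in E(k)$ with $\ell e\neq0$ such that, with $v=x(e)$, the condition $V(t-v,L_\ell(t),L_\ell(v))$ holds for all non-constant $t\in F$.}

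For $c\in k\cup\{\infty\}$, let $W(c)$ be the set of $v\in k$ such that $\theta-v$ is $Y_0$-flat in $M$ for some finite $\theta\in L_\ell^{-1}(c)$. By Lemma~\ref{L:rigid}(2), $|W(c)|\le\ell^2$. In view of (ii) and \eqref{E:fibres}, we need a finite $v\in x(E(k))\setminus W(\infty)$ and $\mu\in k^\times$ with
\begin{equation}\label{E:avoid}
v\notin W(L_\ell(v)-\mu/y)\quad\text{for all }y\in Y.
\end{equation}
Note that $v\notin W(\infty)$ implies $L_\ell(v)\ne\infty$. Choose a finite set $I\subseteq k$ of more than $\ell^2|Y|$ elements of $x(E(k))\setminus W(\infty)$. The group $(k,+)$ is abelian, so it carries a translation-invariant finitely additive probability measure $m$ defined on all subsets. For each $y\in Y$, translation invariance gives
$$\sum_{v\in I}m\{\mu\mid v\in W(L_\ell(v)-\mu/y)\}=\sum_{v\in I}m\{\mu\mid v\in W(-\mu/y)\}\le\ell^2.$$
Summing over $y$, we find $v\in I$ for which the set of $\mu$ violating \eqref{E:avoid} has measure less than $1$. As $m\{0\}=0$, this proves Claim 2.

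\smallskip
Let $R$ consist of the triples $(nz,a,b)$ with $n\ne0$ for which there are $e\in E(D)\setminus\{0\}$ and $c\in D$ with
$$V\bigl(x(z)-x(e),\,x(nz),\,c\bigr)\quad\text{and}\quad V\bigl(x(z-a)-x(e),\,x(nz-b),\,c\bigr).$$
Claim 2 gives (b). For (a), put $d=na-b$. Claim 1, applied at $e$ and at $a\pm e$, gives $x(ne)=x(d+ne)=x(d-ne)$. If $d\neq0$, this forces $d=-2ne$ and $d=2ne$. Hence $2d=0$.
\end{proof}

\section{Application to undecidability of existential theories}

Pheidas \cite{Phe87} proved undecidability for the \emph{natural numbers} with addition and multiplication by powers of $p$. Proposition~\ref{P:wide} does not provide the ordering of $\zz$, so we need a version without it. We retain the classical use of the congruence
\begin{equation}\label{E:binom}
q^r\equiv1+r(q-1)\pmod{(q-1)^2},
\end{equation}
but carry out the arithmetic in the exponents.

\begin{lem}\label{L:powers}
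The positive-existential theory of $(\zz;0,1,+)$ with the relation $\{(p^j,m,p^jm)\mid j\ge0,\ m\in\zz\}$ is undecidable.
\end{lem}
\begin{proof}
Represent a positive integer $a$ by $p^a$. Addition and order of these exponents are positive-existentially definable. By \cite{Mat70} it suffices to define their multiplication.

We can multiply any variable by a polynomial in powers of $p$, so we can express linear congruences modulo such polynomials. Let $q>1$ be a power of $p$. By \eqref{E:binom}, $xy\equiv u\bmod (q-1)$ holds if and only if some power $q'$ of $p$ satisfies
$$q'\equiv1+x(q-1)\quad\text{and}\quad(q'-1)y\equiv u(q-1)\pmod{(q-1)^2}.$$
So we can express all polynomial congruences modulo $q-1$.

Let $\Phi$ be the $p^2$-th cyclotomic polynomial. For positive integers $a_1,\dots,a_4$ with sum $c$, let $\Psi(a_1,\dots,a_4)$ state that there are positive integers $a',a,e,b_1,\dots,b_4$ and integers $t,x_1,\dots,x_4$ such that, with $B=p^a-1$ and for all $j$,
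\begin{enumerate}
\item[(i)] $(p^c-1)^2\mid p^{a'}-1$, $\ a'<a$, and $B^2\mid p^e-1$;
\item[(ii)] $p^{b_j}\equiv1+x_jB\bmod B^2$, and $x_1x_2\equiv x_3x_4\bmod B$;
\item[(iii)] $\Phi(t)(p^{b_j}-p^{a_j})\equiv0\bmod(p^e-1)$.
\end{enumerate}
This is a positive-existential condition on the $p^{a_j}$. We claim that, for multiples $a_j$ of $p$, it is equivalent to $a_1a_2=a_3a_4$. Then $\Psi(pm,pn,p,pl)$ defines $mn=l$.

Suppose that $\Psi$ holds. By \eqref{E:binom}, conditions (i) and (ii) give $a>c(p^c-1)>c^2$, $B\mid e$ and $b_j\equiv ax_j\bmod B$. By Zsigmondy's theorem there is a prime $\ell$ modulo which $p$ has order $a$. Thus $\ell\mid B$, $\ell>a$ and $\ell\nmid p-1$. The integer $(p^\ell-1)/(p-1)$ is prime to $p(p-1)$ and congruent to $1+p$ modulo $p^2$. So it has a prime factor $\ell'\not\equiv1\bmod p^2$, and $p$ has order $\ell$ modulo $\ell'$. Now $\ell'$ divides $p^e-1$ but not $\Phi(t)$, so (iii) gives $a_j\equiv b_j\equiv ax_j\bmod\ell$. Hence $a_1a_2\equiv a_3a_4\bmod\ell$, and equality follows from $\ell>c^2$.

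Conversely, suppose that $a_1a_2=a_3a_4$. Take $a'=c(p^c-1)$, a power $a>a'$ of $p$, and $e=aB$. As $p\nmid B$, we can choose $b_j>0$ with $a\mid b_j$ and $b_j\equiv a_j\bmod B$. Put $x_j=b_j/a$. Then (i) and (ii) hold. For (iii), consider a prime power $\ell'^r$ exactly dividing $p^e-1$. If $\ell'\equiv1\bmod p^2$, we require $t$ to be a root of $\Phi$ modulo $\ell'^r$. Otherwise the order of $p$ modulo $\ell'^r$ divides $aB$ and is not divisible by $p^2$. So it divides $pB$, and hence $b_j-a_j$.
\end{proof}

\begin{thm}\label{T:main}
Let $k$ be a full subfield of $K$ such that $k[\sqrt{-1}]$ is not algebraically closed. Let $C/k$ be a smooth projective geometrically integral curve. Then the existential $\Lar(F_0)$-theory of $K(C)$ is undecidable for some finitely generated subfield $F_0\subseteq k(C)$.
\end{thm}
\begin{proof}
For a finite extension $k'/k$, the field $Kk'(C)=K(C)\otimes_kk'$ is interpretable in $K(C)$ without quantifiers and with parameters in $k$. By the Artin--Schreier theorem, $k'[\sqrt{-1}]$ is not algebraically closed. We may thus replace $(k,K)$ by $(k',Kk')$ at will. Assume that $\sqrt{-1}\in k$ and $C(k)\neq\emptyset$.

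If $G_k$ is a pro-$2$ group, then $k$ is large \cite[Theorem 1.3]{Pop}. Choose a finitely generated field of definition $K_0\subseteq k$ of $C$ whose algebraic closure is not contained in $k$, and hence not in $K$. In this situation \cite[Theorem II]{Daa} gives the assertion with $F_0=K_0(C)$.

Otherwise there is an odd prime $p$ for which a $p$-closure $M$ of $k$ is not algebraically closed. By Kummer theory there is $\alpha\in M^\times\setminus M^{\times p}$. Enlarge $k$ inside $M$ so that $\zeta_p,\alpha\in k$.

\smallskip\noindent\textbf{First case: $M$ is wide.} Let $M'$, $E$, $\gamma$ witness this. The pro-$p$ group $G_{M'}$ has non-abelian image on $T_pE$, so $E$ has no complex multiplication. For a prime $\ell\ne p$, a pro-$p$ subgroup of $\GL_2(\zz_\ell)$ embeds into $\GL_2(\ff_\ell)$ and is abelian, because $p$ is odd. So the commutator $\gamma$ fixes all torsion points of order prime to $p$. Enlarge $k$ inside the fixed field of $\gamma$ so that $E$ and the points of $E[2]$ are defined over $k$. Now Proposition~\ref{P:wide} and Lemma~\ref{L:powers} give the assertion.

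\smallskip\noindent\textbf{Remaining cases: $M$ is not wide.} Enlarge $k$ inside $M$ so that the conclusion of Corollary~\ref{C:covers} holds for all finite subextensions of $M/k$. If \eqref{E:star} fails, enlarge $k$ once more, to the field $k'$ of Lemma~\ref{L:rigid}. Then apply Proposition~\ref{P:model} to $E:y^2=x^3-2x$. By Proposition~\ref{P:star} or Proposition~\ref{P:notstar} there is an evaluation relation $R$.

The set $\mc N$ consists of the primes in one invertible class $r$ modulo $4p$. By the three primes theorem for arithmetic progressions \cite{Ayo}, every sufficiently large integer congruent to $3r$ modulo $4p$ is a sum of three elements of $\mc N$. Let $\varepsilon_1,\dots,\varepsilon_{12}$ run three times through $\pm1,\pm i$. Then each element of $4p\,\zz[i]$ has the form $\sum\varepsilon_j\ell_j$ with $\ell_j\in\mc N$.

Let $R'(n,a,b)$ state that there are $(n_jz,a,b_j)\in R$ with $4pn=\sum\varepsilon_jn_j$ and $4pb=\sum\varepsilon_jb_j$. This implies that $b-na$ is torsion, and $R'(n,a,na)$ holds for all $n\in\zz[i]$ and $a\in E(k)$. With the non-torsion point $a=(-1,1)$, we obtain for $l,m,n\in\zz[i]$ that
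$$l=nm\iff\exists b,b':\ R'(m,a,b)\wedge R'(n,b,b')\wedge R'(l,a,b').$$
So the ring $\zz[i]$ is existentially interpreted on $\zz[i]z$. Hilbert's 10th Problem for $\zz[i]$ is unsolvable \cite{Den75}, and only finitely many parameters have been used.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TI:main}]
Replace $K$ by its relative algebraic closure in $F$, which is a finite extension. By the Artin--Schreier theorem, $K[\sqrt{-1}]$ is not algebraically closed. Apply Theorem~\ref{T:main} with $k=K$.
\end{proof}

To prescribe the coefficients, we use an effective Henkin construction.

\begin{prop}\label{P:Henkin}
Let $K_0\subseteq K$ be finitely generated, and suppose that the existential $\Lar(K_0(T))$-theory of $K(T)$ is decidable. Then some elementary extension $K^*$ of $K$ has a full subfield $k\supseteq K_0$ such that the existential $\Lar(F_0)$-theory of $K^*(T)$ is decidable for every finitely generated $F_0\subseteq k(T)$.
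\end{prop}
\begin{proof}
A \emph{condition} is an existential $\Lar(K_0)$-formula $\psi(\bar x)$ which has solutions in $K(T)$, all of which have their entries in $K$. Since $K$ is existentially closed in $K(T)$, these are exactly its solutions in $K$. Starting from the empty condition, we compute a sequence of stronger and stronger conditions by steps of two kinds. In both, the hypothesis allows us to decide the required test.

(A) Given an existential $\Lar(K_0(T))$-formula $\varphi(\bar x)$, test whether $\psi\wedge\varphi$ has a solution in $K(T)$. Let $\varphi_d(\bar x)$ be the existential $\Lar(K_0)$-formula, obtained by comparing coefficients, which says of constants $\bar x$ that $\varphi(\bar x)$ holds with witnesses of degree at most $d$. If the test succeeds, search for $d$ such that $\psi\wedge\varphi_d$ has a solution, and replace $\psi$ by $\psi\wedge\varphi_d$.

(B) Given a formula $\chi(\bar x,\bar x')$ with new variables $\bar x'$, replace $\psi$ by $\psi\wedge\chi$ if this has a solution. We allow two types of $\chi$, where $G,y_1,\dots,y_r\in K_0[\bar x][X]$:
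\begin{itemize}
\item the leading coefficient of $G$ is non-zero, and $G(x')=0$;
\item $G$ is monic and separable, the $y_j$ and their pairwise differences are units modulo $G$, and $\bar x'$ is the coefficient vector of a unit $c$ modulo $G$ such that each $1+cy_j$ is the $p$-th power of a unit modulo $G$. Here $r\ge4$ and $p$ is any odd prime.
\end{itemize}
For constant $\bar x$, all solutions $\bar x'$ in $K(T)$ are constant; for the second type this is Lemma~\ref{L:RH} in genus $0$. So we again obtain a condition.

Arrange effectively that every step in the variables introduced so far is eventually carried out. By compactness, all conditions are realised by one sequence $e_1,e_2,\dots$ in an elementary extension $K^*$. Put $k=K_0[e_1,e_2,\dots]$. If a formula $\chi(\bar e,\bar x')$ as in (B) has a solution in $K^*$, then its test succeeded, so it has a solution in $k$. The first type shows that $k$ is a relatively algebraically closed subfield of $K^*$, and the second that it is full.

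Finally, $K^*(T)\models\varphi(\bar e)$ if and only if the test in step (A) for $\varphi$ succeeded. Indeed, if it succeeded, some $\varphi_d(\bar e)$ holds in $K^*$. If it failed, no $\psi\wedge\varphi_d$ has a solution in $K$, and hence none has a solution in $K^*$. This is the required decision procedure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TI:rational}]
Suppose first that $K[\sqrt{-1}]$ does not contain $\overline{K_0}$. If the theory were decidable, take $k\subseteq K^*$ as in Proposition~\ref{P:Henkin}. Then $k[\sqrt{-1}]$ does not contain $\overline{K_0}$ either, and Theorem~\ref{T:main} with $C=\pp^1$ gives a contradiction.

Otherwise $R=K\cap\overline{K_0}$ is real closed and $-1$ is not a square in $K$. This case appears in the proof of \cite[Corollary 5.2]{Daa}; here is a short argument following \cite{Den78}. Let $v$ be the $T$-adic valuation, with valuation ring $\mc O_v$. Let $\mc O$ be the set of $t\in K(T)$ for which there is $c\in K(T)$ such that $c^3+1$ is a square and $1+T(1+cT)t^2$ is a sum of two squares. Such a $c$ is constant, and non-zero sums of two squares have even value, so $\mc O\subseteq\mc O_v$. If $t\in R(T)\cap\mc O_v$, then for large $c\in R$ the function $1+T(1+cT)t^2$ is non-negative on $R$, and hence a sum of two squares in $R(T)$. Thus $\mc O_v\cap K_0(T)\subseteq\mc O\subseteq\mc O_v$. By Denef's method, as stated in \cite[Proposition 5.1]{Daa}, the existence of such an existentially $\Lar(K_0(T))$-definable set implies the assertion.
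\end{proof}

\begin{thebibliography}{Mor05}
\bibitem[Ayo53]{Ayo} R.~Ayoub, \emph{On Rademacher's extension of the Goldbach--Vinogradoff theorem}, Trans. Amer. Math. Soc. 74 (1953).
\bibitem[BDD]{BDD} K.~J.~Becher, N.~Daans and P.~Dittmann, \emph{Uniform existential definitions of valuations in function fields in one variable}, arXiv:2311.06044.
\bibitem[CC79]{CTC} J.-L.~Colliot-Th\'el\`ene and D.~Coray, \emph{L'\'equivalence rationnelle sur les points ferm\'es des surfaces rationnelles fibr\'ees en coniques}, Compositio Math. 39 (1979).
\bibitem[Daa]{Daa} N.~Daans, \emph{Existentially defining valuations in function fields over large fields}, arXiv:2512.04896.
\bibitem[Dem]{Dem} J.~Demeyer, \emph{Hilbert's Tenth Problem for function fields over valued fields in characteristic zero}, arXiv:0902.0247.
\bibitem[Den75]{Den75} J.~Denef, \emph{Hilbert's tenth problem for quadratic rings}, Proc. Amer. Math. Soc. 48 (1975).
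\bibitem[Den78]{Den78} J.~Denef, \emph{The Diophantine problem for polynomial rings and fields of rational functions}, Trans. Amer. Math. Soc. 242 (1978).
\bibitem[Eis04]{Eis04} K.~Eisentr\"ager, \emph{Hilbert's Tenth Problem for function fields of varieties over $\mathbb C$}, Int. Math. Res. Not. (2004).
\bibitem[Eis07]{Eis07} K.~Eisentr\"ager, \emph{Hilbert's Tenth Problem for function fields of varieties over number fields and $p$-adic fields}, J. Algebra 310 (2007).
\bibitem[Feh]{Feh} A.~Fehm, \emph{Existential definability in $\ff_p(t)$}, arXiv:2612.11560.
\bibitem[GS17]{GS} P.~Gille and T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, 2nd ed., Cambridge University Press, 2017.
\bibitem[KR92]{KR92} K.~H.~Kim and F.~W.~Roush, \emph{Diophantine undecidability of $\mathbb C(t_1,t_2)$}, J. Algebra 150 (1992).
\bibitem[KR95]{KR95} K.~H.~Kim and F.~W.~Roush, \emph{Diophantine unsolvability over $p$-adic function fields}, J. Algebra 176 (1995).
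\bibitem[Koe02]{Koe02} J.~Koenigsmann, \emph{Defining transcendentals in function fields}, J. Symbolic Logic 67 (2002).
\bibitem[Mat70]{Mat70} Yu.~V.~Matiyasevich, \emph{The Diophantineness of enumerable sets}, Dokl. Akad. Nauk SSSR 191 (1970).
\bibitem[Mor05]{Mor05} L.~Moret-Bailly, \emph{Elliptic curves and Hilbert's tenth problem for algebraic function fields over real and $p$-adic fields}, J. Reine Angew. Math. 587 (2005).
\bibitem[Phe87]{Phe87} T.~Pheidas, \emph{An undecidability result for power series rings of positive characteristic}, Proc. Amer. Math. Soc. 99 (1987).
\bibitem[Pop14]{Pop} F.~Pop, \emph{Little survey on large fields -- old \& new}, in: Valuation theory in interaction, Eur. Math. Soc., 2014.
\bibitem[Sil94]{Sil} J.~H.~Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}, Springer, 1994.
\end{thebibliography}
\end{document}
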